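\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defin}[thm]{Definition}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{notation}[thm]{Notation}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}

\newcommand{\K}{\mathbf{K}}
\newcommand{\sea}{\mathfrak{C}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tp}{\mathbf{tp}}
\newcommand{\gS}{\mathbf{S}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\Un}{\mathsf{U}}
\newcommand{\Wk}{\mathsf{W}}
\newcommand{\ns}{\mathrel{\triangleleft}}

\title[Categoricity and amalgamation in ZFC]{The categoricity spectrum of abstract elementary classes with amalgamation, in ZFC}
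\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that Shelah's categoricity conjecture holds, with the conjectured threshold, for abstract elementary classes with amalgamation. More precisely, if such a class $\K$ has arbitrarily large models and is categorical in one cardinal $\mu \ge \LS(\K)^{+(\omega+\omega)}$, then its categoricity spectrum is an end segment that begins below the Hanf number, and $\K$ is tame. Vasey had obtained these conclusions from the weak generalized continuum hypothesis. We replace the weak diamond by a study of cubes of Ehrenfeucht-Mostowski models over self-similar linear orders.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

A class of structures is \emph{categorical in $\lambda$} when, up to isomorphism, exactly one of its members has cardinality $\lambda$. By Morley's theorem \cite{morley}, for a countable first-order theory this property does not depend on the uncountable cardinal $\lambda$. The main test problem for abstract elementary classes (AECs) is to find the right analog. Write $\LS(\K)$ for the L\"owenheim-Skolem-Tarski number of an AEC $\K$, write $\Cat(\K)$ for the class of cardinals $\mu\ge\LS(\K)$ in which $\K$ is categorical, and let $h(\lambda):=\beth_{(2^\lambda)^+}$.

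\begin{conjecture}[Shelah, {\cite[N.4.3]{shbook}}]\label{conj}
If $\Cat(\K)$ contains one cardinal $\mu\ge h(\LS(\K))$, then it contains every such cardinal.
\end{conjecture}

\subsection{Categoricity with amalgamation}

For classes with amalgamation, Shelah \cite{sh394} transferred categoricity from a large successor down to $h(h(\LS(\K)))$. Grossberg and VanDieren \cite{gv} transferred it upward from a successor, assuming tameness. Shelah and Vasey \cite{shvas} dispensed with both tameness and the successor assumption, at the price of the weak generalized continuum hypothesis (WGCH), which says that $2^\lambda<2^{\lambda^+}$ for all infinite $\lambda$. Vasey then determined the spectrum:

\begin{fact}[{\cite[Corollary 9.7]{vasey}}]\label{vasey-fact}
Assume WGCH. Let $\K$ be an AEC with amalgamation and arbitrarily large models, and let $\kappa=\LS(\K)$. Then $\Cat(\K)$ is empty, or is $[\kappa^{+m},\kappa^{+n}]$ with $m\le n<\omega$, or is $[\chi,\infty)$ with $\chi<h(\kappa)$.
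\end{fact}

\subsection{Categoricity in ZFC}

A recent preprint of OpenAI \cite{oai-ev} proves the eventual form of the conjecture in ZFC, for all AECs. Its hypothesis is in effect categoricity in unboundedly many cardinals. The threshold comes from the axiom of replacement, and no bound on it is given. The companion preprint \cite{oai-ch} refutes Conjecture \ref{conj} under the continuum hypothesis, by a class that fails amalgamation. Esp\'indola \cite{esp} had announced Conjecture \ref{conj}, and a classification of spectra, for all AECs in ZFC. Those statements are incompatible with the example of \cite{oai-ch}. We use none of these three preprints.

This leaves the problem of whether amalgamation is enough for Conjecture \ref{conj} in ZFC.

\subsection{Main results}

We show that it is. No hypothesis beyond ZFC is used in the following.

\begin{thm}[Main theorem]\label{main}
Let $\K$ be an AEC with amalgamation and arbitrarily large models, and let $\kappa=\LS(\K)$. If $\K$ is categorical in some $\mu\ge\kappa^{+(\omega+\omega)}$, then:
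\begin{enumerate}
\item $\Cat(\K)=[\chi,\infty)$ for some $\chi<h(\kappa)$.
\item $\K$ is $\chi'$-tame for some $\chi'<h(\kappa)$.
\end{enumerate}
\end{thm}

Thus for AECs with amalgamation, both Conjecture \ref{conj} and the conjecture of Grossberg and VanDieren that categoricity implies tameness \cite[1.5]{gv} are theorems of ZFC (Corollary \ref{conj-cor}). The bound $h(\kappa)$ on $\chi$ cannot be lowered \cite[Example 9.10]{vasey}. We also describe the bounded spectra (Corollary \ref{list}).

One part of Fact \ref{vasey-fact} is not recovered. Under WGCH a bounded spectrum lies below $\kappa^{+\omega}$. In ZFC we only show that it lies below $\kappa^{+(\omega+\omega)}$, and we do not rule out a gap just below $\kappa^{+\omega}$.

\subsection{Methods}

Since Shelah's work on excellence \cite{sh87b}, upward categoricity transfers have rested on the uniqueness of amalgams of $d$-dimensional cubes of models. In \cite[III.12]{shbook} and \cite{shvas}, the weak diamond turns uniqueness in dimension $d$ at $\lambda^+$ into uniqueness in dimension $d+1$ at $\lambda$. This is the step that we have to replace.

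We first treat cubes of Ehrenfeucht-Mostowski (EM) models. Their index orders (Section \ref{order-sec}) are in the spirit of those of Laver \cite{laver} and Shelah \cite[IV.5]{shbook}. They are chosen so that one cube has many different presentations (Section \ref{cube-sec}). A diagonal argument, which needs no guessing principle, then gives a weak form of uniqueness. At the singular cardinal $\kappa^{+\omega}$ we obtain full uniqueness by pressing down in $\omega$-many presentations of the same cube (Section \ref{uq-sec}). The usefulness of singular cardinals for such purposes is familiar from \cite{sh52} and \cite[Chapter IV]{shbook}. The argument needs the finite successors of $\kappa^{+\omega}$, which accounts for our threshold.

In Section \ref{fine-sec} we pass from EM cubes to cubes dominated by realizations of a minimal type. These are higher-dimensional versions of the uniqueness triples of \cite[Chapter II]{shbook}. Marked finite systems, a minimal type and cardinals of countable cofinality also play a central role in \cite{oai-ev}, where the work is done at large strong limit cardinals. Section \ref{transfer-sec} finishes with Vaughtian pairs, following the pattern of \cite{sh394} and \cite{gv}.

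\section{Preliminaries}

We assume the basic theory of AECs, as in \cite{baldwin}. For linear orders $I$ and $J$, $I^*$ is the reverse of $I$, and $I\times J$ is the sum of $I$-many copies of $J$. The following is in force until the end of Section \ref{transfer-sec}.

\begin{hypothesis}\label{hyp}
$\K$ is an AEC with amalgamation, joint embedding and arbitrarily large models, $\kappa=\LS(\K)$, and $\K$ is categorical in $\mu>\kappa$.
\end{hypothesis}

\subsection{Limit models and types}

We work in a monster model $\sea$ and write $\le$ for the order of $\K$. Tuples may be infinite, and a set used as a tuple carries a fixed enumeration. We write $b\equiv_A b'$, and say that $b$ and $b'$ have the same type over $A$, if an automorphism of $\sea$ fixes $A$ pointwise and sends $b$ to $b'$. A map is \emph{elementary} if it extends to an automorphism of $\sea$. Every $\K$-embedding between submodels of $\sea$ is elementary.

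Let $M\le N$ be in $\K_\lambda$. Recall that $N$ is \emph{universal over $M$} if every extension of $M$ in $\K_\lambda$ embeds in $N$ over $M$. It is \emph{limit over $M$} if it is the union of a continuous chain in $\K_\lambda$ of limit length that starts at $M$ and in which each successor is universal over its predecessor. We say that $N$ is \emph{limit over a set $A$} if it is limit over some model containing $A$.

The next fact is due to Shelah, Villaveces, VanDieren and Vasey \cite{shvi, vd-sym, vd-sat, vas-uq, vas-sat}. It is collected in \cite[Facts 2.4, 2.7, 2.9]{vasey}.

\begin{fact}\label{struct}
Let $\kappa\le\lambda<\mu$.
\begin{enumerate}
\item Over every $M\in\K_\lambda$ there is a limit model, unique up to isomorphism over $M$. Any two limit models in $\K_\lambda$ are isomorphic.
\item If $\lambda>\kappa$, the limit models in $\K_\lambda$ are the saturated ones, and the $\lambda$-saturated models form an AEC with L\"owenheim-Skolem-Tarski number $\lambda$. The model of cardinality $\mu$ is saturated.
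\item There is a nonforking relation for types of elements over limit models in $\K_\lambda$. It is invariant, monotone and transitive. Nonforking extensions exist and are unique, and those of a nonalgebraic type are nonalgebraic. A type over the union of a continuous chain of limit models of limit length $<\lambda^+$, each universal over the previous one, does not fork over some member of the chain.
\end{enumerate}
\end{fact}

We often use the following consequences of (1), for models in $\K_\lambda$. Any two limit models over a set $A$ are isomorphic over $A$, since both are isomorphic over $A$ to a limit model over their union. Hence, if $T$ is limit over $A$, every elementary permutation of $A$ extends to an automorphism of $T$. Also, every tuple of length at most $\lambda$ can be moved into $T$ over $A$.

A type over a limit model $M$ is \emph{minimal} if it has exactly one nonalgebraic extension to each limit model $N\ge M$ of the same cardinality.

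\begin{lem}\label{types}
Let $M\le N$ be limit models in $\K_\lambda$, $\kappa\le\lambda<\mu$.
\begin{enumerate}
\item If $p,r\in\gS(N)$ do not fork over $M$, then $(M,p\rest M,r\rest M)\cong(N,p,r)$.
\item Every nonalgebraic type over $M$ has a minimal extension over some limit model in $\K_\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By comparing both sides with a limit model over $N$, we may assume that $N$ is limit over $M$. There is $M^-$ such that $M$ is limit over $M^-$ and neither type forks over $M^-$. Any isomorphism from $M$ to $N$ over $M^-$ works.

(2) Otherwise we get an $\omega$-chain of limit models, each universal over the previous one, and an increasing chain of types that forks at every step. An increasing $\omega$-chain of types has an upper bound \cite[Chapter 11]{baldwin}, contradicting Fact \ref{struct}(3).
\end{proof}

\subsection{EM models}

Fix an EM blueprint for $\K$ of size $\kappa$. Let $F(I)\in\K$ be the reduct of the model it generates from the linear order $I$. Order embeddings induce $\K$-embeddings, which we denote by the same letters. Each element of $F(I)$ depends on finitely many points of $I$.

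\begin{lem}\label{room}
Let $I\subseteq I'$ be linear orders of cardinality $\lambda\in[\kappa,\mu)$. Suppose that some convex subset of $I'$ is disjoint from $I$ and embeds every ordinal below $\lambda^+$. Then $F(I')$ is universal over $F(I)$. If there are infinitely many disjoint such sets, then $F(I')$ is limit over $F(I)$.
\end{lem}
\begin{proof}
Insert a copy of $\mu$ into $I$ at the cut of the convex set. The resulting model is saturated, so any extension of $F(I)$ in $\K_\lambda$ embeds into it over $F(I)$. The image uses at most $\lambda$ new points, and these can be embedded in the convex set. For the second statement, add the convex sets one at a time.
\end{proof}

The lexicographic order on ${}^{<\omega}\lambda$ embeds every ordinal below $\lambda^+$. So the limit model in $\K_\lambda$ has the form $F(I)$.

\begin{lem}\label{big}
Let $M\le N$, with $M$ a limit model of cardinality $\lambda<\mu$ and $N\in\K_\mu$. Every nonalgebraic $p\in\gS(M)$ has $\mu$ realizations in $N$.
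\end{lem}
\begin{proof}
We may take $M=F(I)$ and $N=F(I+\mu)$. By Fact \ref{struct}, $p$ has at least $\lambda^+$ realizations in $N$. So one term, with fixed parameters from $I$, gives two different realizations on increasing tuples from $\mu$. By indiscernibility it gives $\mu$ of them.
\end{proof}

\subsection{Slices}

Let $T\in\K_{\lambda^+}$, and write it as the union of a continuous chain $\langle T_\delta:\delta<\lambda^+\rangle$ in $\K_\lambda$. For $S\subseteq T$ put $S_\delta=S\cap T_\delta$. The \emph{slice} of $(T,S^1,\dots,S^r)$ at $\delta<\gamma$ is $(T_\gamma,S^1_\gamma,\dots,S^r_\gamma,T_\delta)$. A property holds for \emph{almost all} slices if there is a club $E\subseteq\lambda^+$ such that it holds whenever $\delta<\gamma$ are in $E$ and $\cf\gamma=\omega$. There is no restriction on $\cf\delta$. This notion does not depend on the chain.

\section{Self-similar orders}\label{order-sec}

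This section is purely combinatorial. Its goal is Theorem \ref{orders}.

A \emph{colored order} is a linear order in which each point is assigned a set of colors. We call this set the \emph{color} of the point. The point is \emph{colorless} if the set is empty. Isomorphisms are required to preserve colors.

\begin{defin}
For a colored order $Z$, let $\widehat Z=\{\bot\}+Z+Z^*+\{\top\}$, with $\bot$ and $\top$ colorless. Let $L(Z)$ be the set of $\omega$-sequences from $\widehat Z$ that are eventually $\bot$ or eventually $\top$. Order it lexicographically. The color of a sequence is the union of the colors of its entries.
\end{defin}

We call the points of $Z$ \emph{letters}. The operation $L$ preserves inclusions and unions of chains. If we add a new color to the letters outside $Z_0\subseteq Z$, then $L(Z_0)$ is the set of points lacking that color. We use such \emph{auxiliary colors} to make isomorphisms respect given suborders.

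The \emph{cone} of a finite sequence $s$ from $\widehat Z$ is the interval $[s\bot^\omega,s\top^\omega]$. A \emph{pattern of color $v$} is a colored order with first and last points, both of color $v$, in which every color contains $v$. A \emph{piece} of $L(Z)$ is a nonempty interval $[s\bot^\omega,t\top^\omega]$ that is a pattern. All cones, including $L(Z)$ itself, are pieces. We say that $Z$ \emph{generates} a pattern $Y$ if some piece of $L(Z)$ is a sum $\sum_{y\in Y}P_y$ of pieces, where $P_y$ has the color of $y$.

\begin{lem}\label{gen}
If $Z$ generates $Y$, then every piece with the color of $Y$ is such a sum. The patterns generated by $Z$ include $\widehat Z$, and are closed under:
\begin{enumerate}
\item reversal, and passing to an interval that is a pattern;
\item adding to all points the color of some point of $L(Z)$;
\item replacing each point by a generated pattern of the same color;
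\item collapsing disjoint intervals that are patterns to points of the same color.
\end{enumerate}
\end{lem}
\begin{proof}
A piece of color $v$ contains the cone of a sequence $s$ of color $v$. Prefixing by $s$ copies the given sum into this cone. Now enlarge the first and last summands. This proves the first statement, and (3) follows. Prefixing also gives (2). The cones of length one show that $\widehat Z$ is generated. Reversal holds since $\widehat Z\cong\widehat Z^*$, and the rest is clear.
\end{proof}

\begin{lem}\label{mutual}
If $Z$ generates $\widehat{Z'}$ and $Z'$ generates $\widehat Z$, then any piece of $L(Z)$ is isomorphic to any piece of $L(Z')$ of the same color.
\end{lem}
\begin{proof}
By Lemma \ref{gen}, $Z'$ generates each lexicographic power $\widehat Z^k$ and each interval of it that is a pattern. The same holds with the roles exchanged. We build finer and finer partitions of the two given pieces into pieces, matched by bijections that preserve order and color. At an even stage $r$, split each piece on the side of $Z$ into cones of one length $k\ge r$, and split its partner according to the same pattern. At odd stages exchange the roles.

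Map the endpoints of each piece to the corresponding endpoints of its partner. These maps extend one another. On both sides, every point is eventually an endpoint, so their union is an isomorphism.
\end{proof}

Let $Q=\mathbb{Q}\times 2$. This order has adjacent pairs, and $Q\cong Q^*\cong Q+Q\cong\omega\times Q$. A \emph{decoration} is a function $\varphi$ on the infinite regular cardinals such that $\varphi(\rho)$ is an ordinal with $1\le\varphi(\rho)<\rho$. Let $D_i=\varphi(\cf i)^*\times Q$ for limit $i$, and $D_i=Q$ for all other ordinals $i$. Put
\[R_\varphi[\alpha,\beta)=\sum_{\alpha\le i<\beta}D_i .\]
The \emph{plain} decoration is constantly $1$. For it, $R_\varphi[\alpha,\beta)=[\alpha,\beta)\times Q$.

\begin{defin}
$Z$ is \emph{$(\lambda,\varphi)$-long} if it has a colorless convex subset isomorphic to $R_\varphi[0,\lambda+1)$. A \emph{$(\lambda,\varphi)$-segment} is an order isomorphic to $R_\varphi[\alpha,\beta)$ or its reverse, where $\alpha<\beta<\lambda^+$, $D_\alpha=Q$, and $\beta$ is a successor or has cofinality $\omega$.
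\end{defin}

\begin{lem}\label{segment}
If $Z$ is $(\lambda,\varphi)$-long, then every colorless $(\lambda,\varphi)$-segment is a $\mathbb{Z}$-indexed sum of patterns generated by $Z$. Hence every piece of $L(Z)$ embeds every ordinal below $\lambda^+$.
\end{lem}
\begin{proof}
Let $\mathcal{G}$ be the class of colorless $\mathbb{Z}$-indexed sums of generated patterns. Cutting at adjacent pairs shows $Q\in\mathcal{G}$.

Let $\sigma\le\lambda$, and replace some of the copies of $Q$ that make up $R_\varphi[0,\sigma+1)$ by members of $\mathcal{G}$. The result is in $\mathcal{G}$. Indeed, split each copy of $Q$ as a $\mathbb{Z}$-sum of patterns. The interval from a summand of the first copy to a summand of the last copy is generated. Apply Lemma \ref{gen}(4) and then (3) to it. What remains on the two sides is an $\omega^*$-sum and an $\omega$-sum of generated patterns. The case $\sigma=1$ shows that $\mathcal{G}$ is closed under finite sums and, after regrouping, under $\omega$-sums.

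Now use induction on $\beta$. The only case left is $\beta=\delta+1$ with $\delta>\alpha$ a limit. Let $\sigma=\cf\delta$. Choose an increasing continuous $\langle\delta_i:i\le\sigma\rangle$ from $\alpha$ to $\delta$ such that each $\delta_{i+1}$ is a successor greater than $\delta_i+1$. Then $D_{\delta_i}\cong D_i$. So $R_\varphi[\alpha,\beta)$ arises from $R_\varphi[0,\sigma+1)$ by replacing, for $i<\sigma$, the last copy of $Q$ in $D_i$ by $Q+R_\varphi[\delta_i+1,\delta_{i+1})\in\mathcal{G}$.

Every ordinal below $\lambda^+$ embeds in a bounded part of a segment, hence in a finite sum of generated patterns. Finite chains are generated, so such a sum is generated. This gives the last statement.
\end{proof}

\begin{thm}\label{orders}\
\begin{enumerate}
\item \emph{Replacement.} Let $Z'$ be obtained from $Z$ by replacing disjoint convex $(\lambda,\varphi)$-segments, each of constant color, by $(\lambda,\varphi)$-segments of the same colors. Suppose that a convex set witnessing that $Z$ is $(\lambda,\varphi)$-long lies in the set $Z_0$ of untouched letters. Then there is an isomorphism $L(Z)\cong L(Z')$ fixing $L(Z_0)$ pointwise.
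\item \emph{Rearrangement.} Let $Z=Z_1+\dots+Z_r$, where each $Z_i$ begins and ends with a colorless copy of $Q$. Let $Z'$ be obtained by permuting the summands and reversing some of them. Then $L(Z)\cong L(Z')$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Split the old and the new segments as in Lemma \ref{segment}. This gives $\widehat Z=\sum_tY_t$ and $\widehat{Z'}=\sum_tY'_t$ over a common index order. Here either $Y_t=Y'_t$ is one point of $\widehat{Z_0}$, or $Y_t$ and $Y'_t$ are patterns of the same color, generated by both $Z$ and $Z'$. By Lemma \ref{gen}, Lemma \ref{mutual} applies. Now $L(Z)\setminus L(Z_0)$ is partitioned into the pieces consisting of all sequences that begin with a given finite sequence from $\widehat{Z_0}$ and continue with a point of a given $Y_t$ of the second kind. The same holds for $Z'$. Map each piece isomorphically onto its counterpart.

(2) Cut the first and last copy of $Q$ in each $Z_i$ at an adjacent pair. Then $\widehat Z$ and $\widehat{Z'}$ are finite sums of the same patterns, all with colorless endpoints. So Lemma \ref{mutual} applies.
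\end{proof}

\section{Standard cubes}\label{cube-sec}

\begin{hypothesis}\label{hyp2}
In Sections \ref{cube-sec}--\ref{fine-sec}, $\mu\ge\kappa^{+(\omega+\omega)}$. We put $\nu=\kappa^{+\omega}$ and $\Lambda=\{\nu^{+k}:k<\omega\}$. The letter $\lambda$ ranges over $\Lambda$.
\end{hypothesis}

A \emph{$d$-cube} is a family $\langle T[v]:v\subseteq d\rangle$ of models with $T[v]\le T[w]$ for $v\subseteq w$. Its \emph{top} is $T[d]$, its \emph{face $j$} is $T^j=T[d\setminus\{j\}]$, and its \emph{boundary} is $\bigcup_{j<d}T^j$. Its \emph{subcubes} are the families $\langle T[w]:w\subseteq v\rangle$. An isomorphism of cubes is an isomorphism of the tops that respects every $T[v]$. A slice of a $d$-cube is a $(d+1)$-cube whose face $d$ is $T_\delta$.

If $Z$ has colors in $d$, the \emph{cube of $Z$} has $T[v]=F(L(Z[v]))$, where $Z[v]$ consists of the letters whose color is contained in $v$. We write $Y^{(j)}$ for $Y$ with constant color $\{j\}$. Summands without a superscript are colorless, unless we say otherwise.

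\begin{defin}
A \emph{standard order of level $\lambda$} has the form
\[Z=O+C_{d-1}+\dots+C_0,\qquad C_j=\sigma_j\times Q+Q^{(j)}+\tau_j^*\times Q .\]
Here $\sigma_j,\tau_j<\nu$ are infinite regular cardinals. The order $O$ is colorless, has cardinality $\lambda$, begins and ends with a copy of $Q$, and is $(\lambda,\varphi)$-long for a decoration $\varphi$ that equals $1$ below $\nu$. The \emph{type} of $Z$ is $(\bar\sigma,\bar\tau)$. A cube is \emph{standard} if it is isomorphic to the cube of a standard order.

For $0<i<\sigma_j$, let $T^j_i\le T^j$ be obtained by shortening $\sigma_j\times Q$ to $i\times Q$ in $C_j$. A subset of $T^j$ is \emph{left-bounded} if it is contained in some $T^j_i$. \emph{Right-bounded} subsets are defined by shortening $\tau_j^*\times Q$ to $l^*\times Q$.
\end{defin}

We abbreviate $C_{d-1}+\dots+C_0$ by $\bar C$, and put $O_\lambda=(\lambda+1)\times Q$.

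\begin{lem}\label{iso}
Consider standard orders of level $\lambda$ with $d$ colors.
\begin{enumerate}
\item The top of the cube is limit over the boundary. Subcubes are standard.
\item The cubes of two orders with the same $\bar\sigma$ are isomorphic by a map under which the left-bounded subsets of each face correspond.
\item The cube of an order of type $(\bar\sigma,\bar\tau)$ is isomorphic to the cube of one of type $(\bar\tau,\bar\sigma)$ by a map that exchanges left-bounded and right-bounded sets. Permuting the directions gives the cube of an order of the permuted type, with the same left-bounded sets.
\item Any two standard $d$-cubes of cardinality $\lambda$ are isomorphic.
\end{enumerate}
\end{lem}
\begin{proof}
A proper cone that has all $d$ colors misses the index set of every face, and it contains infinitely many disjoint pieces. So the first part of (1) follows from Lemmas \ref{room} and \ref{segment}. The second part, and (3), follow by rearrangement. For (3), give an auxiliary color of its own to each copy of $Q$ in $C_j$ other than the two outermost ones. Part (4) follows from (2) and (3), passing through the types $(\bar\sigma,\bar\omega)$, $(\bar\omega,\bar\sigma)$ and $(\bar\omega,\bar\omega)$.

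We prove (2) by induction on $d$, for all levels at once. For $d=0$ it is the uniqueness of limit models. Let $Z=O+C_d+\bar C$ have decoration $\varphi$, and put
\[Z^+=O+R_\varphi[0,\lambda^+)+\tau_d^*\times Q+\bar C .\]
This is a standard order of level $\lambda^+$ with $d$ colors: redefine $\varphi(\lambda^+)$ to be $\tau_d$. Filter its cube by shortening $R_\varphi[0,\lambda^+)$. For almost all $(\delta,\gamma)$, the slice is the cube of
\[O+R_\varphi[0,\delta)+R_\varphi[\delta,\gamma)^{(d)}+\tau_d^*\times Q+\bar C,\]
and each $T^j_i$ meets the slice in the model generated by the corresponding letters.

Suppose that $\cf\delta=\sigma_d$. Since $\varphi=1$ below $\nu$, the order $R_\varphi[\delta,\gamma)$ is a segment, and $R_\varphi[0,\delta)$ is a sum of $\sigma_d$ segments. Replace each of these by $Q$, using auxiliary colors. This identifies the slice with the cube of $Z$. The left-bounded subsets of face $d$ become the subsets of the models $T_\xi$, $\xi<\delta$. Those of the other faces become the traces of the left-bounded sets of $Z^+$.

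Now do this for both given orders. The induction hypothesis gives an isomorphism at level $\lambda^+$. It respects the filtrations on a club, so it restricts to an isomorphism between suitable slices.
\end{proof}

The standard $0$-cubes are the saturated models. The standard $1$-cubes are the pairs $M\le N$ with $M$ saturated and $N$ limit over $M$.

\begin{lem}\label{slices}\
\begin{enumerate}
\item If $\delta<\gamma<\lambda^+$, $\delta$ is a limit and $\cf\gamma=\omega$, then the cube of
\[O_\lambda+\delta\times Q+([\delta,\gamma)\times Q)^{(d)}+Q+\bar C\]
is standard. If $\cf\delta<\nu$, it can be presented with $\sigma_d=\cf\delta$, in such a way that the left-bounded subsets of face $d$ are those obtained by shortening $\delta$, and those of the other faces are the evident ones.
\item Almost all slices of a standard cube of cardinality $\lambda^+$ are standard.
\item In a standard cube, $T[v]\cap T[w]=T[v\cap w]$.
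\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\rho=\cf\delta$. By replacement, we may change the middle part to $\rho\times Q+Q^{(d)}+Q$. This settles the case $\rho<\nu$. In general, reverse the middle part to $Q+Q^{(d)}+\rho^*\times Q$. By replacement again, the resulting cube is isomorphic to almost every slice, taken at two ordinals of cofinality $\omega$, of the cube of
\[O_\lambda+\lambda^+\times Q+\rho^*\times Q+\bar C .\]
This order is standard of level $\lambda^+$. By Lemma \ref{iso}(4), its cube does not depend on $\rho$. So we are reduced to $\rho=\omega$.

Part (2) follows from (1) and Lemma \ref{iso}(4). Part (3) follows from (2) by induction on the dimension.
\end{proof}

\section{Uniqueness for standard cubes}\label{uq-sec}

A \emph{boundary automorphism} of a $d$-cube is a permutation of its boundary that restricts to an automorphism of $T[v]$ for each $v\ne d$. We show that in a standard cube all boundary automorphisms are elementary. By Lemma \ref{iso}(1), an elementary one extends to an automorphism of the cube.

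\begin{defin}
Let $f\le d$.
\begin{enumerate}
\item $\Un(d,f,\lambda)$ says: in a standard $d$-cube of cardinality $\lambda$, every boundary automorphism that fixes at least $f$ faces pointwise is elementary.
\item $\Wk(d,f,\lambda)$ says the following about the cube of any standard order of level $\lambda$ with $d$ colors. Let $P\subseteq d$ have size $f$, and let $g$ be a boundary automorphism that fixes $T^j$ pointwise for $j\in P$. Then $g$ is elementary on every set
\[A^\flat=\bigcup_{j\in P}T^j_{i_j}\cup\bigcup_{j\notin P}T^j\qquad(i_j<\sigma_j).\]
\item For sets $B$ and $D$, we write $B\ns D$ if any two tuples from $B$ that have the same type over $B\cap D$ have the same type over $D$.
\end{enumerate}
\end{defin}

\subsection{Consequences of uniqueness}

\begin{lem}\label{extend}
Assume $\Un(e,0,\lambda)$ for all $e\le d$. View a standard $(d+1)$-cube of cardinality $\lambda$ as a pair $X\le X'$ of $d$-cubes. Every boundary automorphism of $X$ that fixes the faces in $P$ pointwise extends to a boundary automorphism of $X'$ that fixes the faces in $P$ pointwise.
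\end{lem}
\begin{proof}
Define the extension on $X'[v]$, $v\ne d$, by induction on $|v|$. If $v$ omits a member of $P$, take the identity. Otherwise, what has been defined on $X[v]$ and on the $X'[w]$, $w\subsetneq v$, is a boundary automorphism of a standard $(|v|+1)$-cube. So it extends to the top $X'[v]$.
\end{proof}

\begin{lem}\label{up}
$\Un(d,f,\lambda)$ and $\Un(d+1,f,\lambda)$ together imply $\Un(d,f,\lambda^+)$.
\end{lem}
\begin{proof}
Let $g$ be given on the boundary $A$. Take a club of $\delta$ such that $g[A_\delta]=A_\delta$ and the slices at consecutive points are standard. Along it, build an increasing continuous chain of automorphisms $h_\delta\supseteq g\rest A_\delta$ of $T_\delta$. The first one exists by $\Un(d,f,\lambda)$. If $\gamma$ is the next point after $\delta$, then $h_\delta\cup(g\rest A_\gamma)$ is a boundary automorphism of the slice that fixes $f$ faces. So it extends to $T_\gamma$.
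\end{proof}

\begin{lem}\label{tuple}
Assume $\Un(d+1,d,\lambda)$. In a standard $(d+1)$-cube of cardinality $\lambda$, we have $T^i\ns\bigcup_{j\ne i}T^j$ for every $i$.
\end{lem}
\begin{proof}
Take a standard $d$-cube of cardinality $\lambda^+$, with top $T$ and boundary $A$. By Lemma \ref{iso}, it suffices to show $T_\delta\ns A_\gamma$ for almost all $(\delta,\gamma)$. Let $T'$ be limit over $T$. With $T'$ as its top, the cube is still standard. Since $(T,T')$ is a standard $1$-cube, $T'_\delta$ is limit over $T_\delta$ for club many $\delta$. So if $b\equiv_{A_\delta}b'$ are in $T_\delta$, some automorphism of $T'_\delta$ over $A_\delta$ sends $b$ to $b'$. By $\Un(d+1,d,\lambda)$, its union with $\id_{A_\gamma}$ is elementary.
\end{proof}

\subsection{Weak uniqueness}

\begin{notation}\label{ambient}
In the next two lemmas, $\bar C$ has $d\ge1$ colors, and for $0<\xi\le\lambda^+$ we put
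\[Z(\xi)=O_\lambda+\xi\times Q+Q+\bar C .\]
Its cube has top $T_\xi$ and boundary $A_\xi$. Given $P\subseteq d$ and successor ordinals $i_j<\sigma_j$ for $j\in P$, we have the subset $A^\flat_\xi\subseteq A_\xi$. It is the boundary of the cube obtained by adding the color $j$ to $[i_j,\sigma_j)\times Q\subseteq C_j$ for each $j\in P$. Call the recolored sum $\bar C^\flat$. We omit the subscript $\xi=\lambda^+$. Note that $Z(\lambda^+)$ is standard of level $\lambda^+$. We write $X(\delta,\gamma)$ for the $(d+1)$-cube of Lemma \ref{slices}(1). Its boundary is $T_\delta\cup A_\gamma$.
\end{notation}

The next lemma takes the place of the weak diamond argument.

\begin{lem}\label{diag}
Assume $\Un(e,0,\lambda)$ for all $e\le d$. Then $\Wk(d,f,\lambda^+)$ implies $\Wk(d+1,f+1,\lambda)$.
\end{lem}
\begin{proof}
Take a counterexample. We may assume that its fixed faces are those in $P\cup\{d\}$, with $P\subseteq d$. By Lemmas \ref{iso}(2) and \ref{slices}(1), we can copy it onto $X(\delta,\delta+\omega)$ for every $\delta<\lambda^+$ of cofinality $\sigma_d$. By Fodor's lemma, there are a stationary set $S$ of such $\delta$, one choice of the $i_j$, and one tuple $c$ enumerating some $T_\xi$, with the following property. For $\delta\in S$ there is a boundary automorphism $e_\delta$ of $A_{\delta+\omega}$ that fixes $A_\delta$ and the faces in $P$ pointwise, and satisfies
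\begin{equation}\label{bad}
(c,A^\flat_{\delta+\omega})\not\equiv(c,e_\delta A^\flat_{\delta+\omega}).
\end{equation}

Call a tuple \emph{$\delta$-bounded} if it lies in $T_\zeta$ for some $\zeta<\delta$. Two $\delta$-bounded tuples with the same type over $A^\flat_\delta$ have the same type over $A^\flat_{\delta+\omega}$. Indeed, replacement gives an isomorphism $T_{\delta+\omega}\to T_{\zeta+1}$ over $T_\zeta$ that sends $A^\flat_{\delta+\omega}$ onto $A^\flat_{\zeta+1}$.

We build an increasing continuous chain of boundary automorphisms $g_\delta$ of $A_\delta$, for limit $\delta<\lambda^+$. Each fixes the faces in $P$ pointwise, and so maps $A^\flat_\delta$ onto itself. For $\delta\in S$ we require:
\begin{equation}\label{kill}
\text{no $\delta$-bounded $c'$ satisfies }(c',g_{\delta+\omega}A^\flat_{\delta+\omega})\equiv(c,A^\flat_{\delta+\omega}).
\end{equation}
Given $g_\delta$, Lemma \ref{extend} gives an extension $g'$ to $A_{\delta+\omega}$. Let $\delta\in S$, and write $D=A^\flat_{\delta+\omega}$. Suppose that \eqref{kill} fails both for $g'$ and for $g'e_\delta$, with witnesses $c'$ and $c''$. These have the same type over $A^\flat_\delta$, hence over $D$. Therefore
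\[(c,e_\delta D)\equiv(c',g'e_\delta D)\equiv(c'',g'e_\delta D)\equiv(c,D),\]
contrary to \eqref{bad}. So one of the two maps can be taken as $g_{\delta+\omega}$.

Let $g=\bigcup_\delta g_\delta$. By $\Wk(d,f,\lambda^+)$ there is $c'$ with $(c',gA^\flat)\equiv(c,A^\flat)$. As $T$ is limit over $A$, we may take $c'$ in $T$. Then $c'$ is $\delta$-bounded for all large $\delta\in S$, contradicting \eqref{kill}.
\end{proof}

Lemma \ref{diag} adds a fixed face. We also have to add faces that are moved.

\begin{lem}\label{moved}
Let $f<d$. Assume $\Un(e,0,\lambda)$ for all $e\le d$, and $\Un(d+1,f+1,\lambda)$. Then $\Wk(d,f,\lambda^+)$ implies $\Wk(d+1,f,\lambda)$.
\end{lem}
\begin{proof}
We may assume that $g$ is a boundary automorphism of some $X(\delta,\gamma)$ and that its fixed faces are those in $P\subseteq d$. Let $x$ enumerate $A^\flat_\gamma$. We must show $(T_\delta,x)\equiv(gT_\delta,gx)$.

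By iterating Lemma \ref{extend}, extend $g\rest A_\gamma$ to a boundary automorphism $g^+$ of $A$ that fixes the faces in $P$ and preserves $A_\varepsilon$ for all limit $\varepsilon\ge\gamma$. By $\Wk(d,f,\lambda^+)$, there is a tuple $b$ in $T$ with
\begin{equation}\label{b}
(b,g^+A^\flat)\equiv(T_\delta,A^\flat).
\end{equation}
Choose $\gamma<\beta<\varepsilon<\lambda^+$, with $\beta$ and $\varepsilon$ of cofinality $\omega$, such that $b$ lies in $T_\beta$. Let $Y=[\delta,\beta)\times Q$. Let $A'$ be the boundary of the cube of $Z(\varepsilon)\setminus Y$. Replacement gives an isomorphism $\pi:L(Z(\gamma))\to L(Z(\varepsilon)\setminus Y)$ over $L(Z(\delta))$ that respects the colorings of both $\bar C$ and $\bar C^\flat$. It maps $A_\gamma$ onto $A'$.

\smallskip\noindent\underline{Claim 1}: $(T_\delta,x)\equiv(b,\pi gx)$.

\noindent\underline{Proof of Claim 1}: If we give $Y$ the color $d$, the cube of $Z(\varepsilon)$ is isomorphic to $X(\delta,\beta)$. So by Lemma \ref{extend}, the map $\pi g\pi^{-1}$ on $A'$ extends to a boundary automorphism $g'$ of $A_\varepsilon$ that fixes the faces in $P$. Then $k=(g^+)^{-1}g'$ fixes $A_\delta$ pointwise. Hence $k\cup\id_{T_\delta}$ is a boundary automorphism of $X(\delta,\varepsilon)$ with $f+1$ fixed faces, and so it is elementary. Using \eqref{b} in the last step,
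\[(T_\delta,x)\equiv(T_\delta,\pi x)\equiv(T_\delta,k\pi x)=(T_\delta,(g^+)^{-1}\pi gx)\equiv(b,\pi gx).\quad\dagger_{\text{Claim 1}}\]

\smallskip\noindent\underline{Claim 2}: Tuples from $T_\beta$ with the same type over $A^\flat_\delta$ have the same type over $\pi[A^\flat_\gamma]$.

\noindent\underline{Proof of Claim 2}: Give the letters of $Y$ all the colors $0,\dots,d-1$, and consider
\[Z^\sharp=O_\lambda+\delta\times Q+Y+(\lambda^+)^*\times Q+\lambda^+\times Q+Q+\bar C^\flat .\]
Without $Y$, its cube is standard, by replacement inside $\bar C^\flat$. Adding $Y$ changes only the top, which is still limit over the boundary. So the cube of $Z^\sharp$ is standard. Filter it by shortening both copies of $\lambda^+$, and take a standard slice at two ordinals of cofinality $\omega$. Since $f+1\le d$, Lemma \ref{tuple} applies to face $d$ of this slice.

The slice has two convex sets of letters of color $d$. Delete the second one. This changes neither face $d$ nor its intersection with the other faces, so the conclusion of Lemma \ref{tuple} for face $d$ persists. By replacement, what is left is isomorphic to the cube of
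\[O_\lambda+\delta\times Q+Y+([\beta,\varepsilon)\times Q)^{(d)}+Q+\bar C^\flat .\]
Its face $d$ is $T_\beta$. The union of its other faces is $\pi[A^\flat_\gamma]$, which meets $T_\beta$ in $A^\flat_\delta$. $\dagger_{\text{Claim 2}}$

\smallskip
By \eqref{b}, $b$ and $gT_\delta$ have the same type over $A^\flat_\delta$. Both lie in $T_\beta$. By the two claims, and since $\pi$ fixes $T_\delta$ pointwise,
\[(T_\delta,x)\equiv(b,\pi gx)\equiv(gT_\delta,\pi gx)\equiv(gT_\delta,gx).\qedhere\]
\end{proof}

\subsection{From weak to full uniqueness}

The following is the only place where the singularity of $\nu$ is used.

\begin{lem}\label{singular}
$\Wk(d,f,\nu)$ implies $\Un(d,f,\nu)$.
\end{lem}
\begin{proof}
Fix a standard $d$-cube of cardinality $\nu$, with top $T$ and boundary $A$. Let $g$ be a boundary automorphism that fixes $f$ faces. Put $\rho_k=\kappa^{+(k+2)}$. By Lemma \ref{iso}(2),(3), we can choose for each $k<\omega$ a presentation of this cube by an order $O_\nu+\bar C$ with all $\sigma_j=\rho_k$ and all $\tau_j=\rho_{k+1}$, so that the right-bounded sets of presentation $k$ are the left-bounded sets of presentation $k+1$. Let $\mathcal{I}_k$ consist of the sets $\bigcup_{j<d}B_j$, where $B_j\subseteq T^j$ is left-bounded in presentation $k$. By $\Wk(d,f,\nu)$, the map $g^{-1}$ is elementary on each member of each $\mathcal{I}_k$.

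Let $c$ be a tuple from $T$. Call $c'$ a \emph{$k$-image} of $c$ if $(c',B)\equiv(c,g^{-1}B)$ for all $B\in\mathcal{I}_k$.

\smallskip\noindent\underline{Claim}: If $c$ has length at most $\kappa^{+k}$, then it has a $k$-image. Any $k$-image and any $(k+1)$-image of $c$ have the same type over $A$.

\noindent\underline{Proof of Claim}: Work in presentation $k$, and write $\sigma=\rho_k$ and $\tau=\rho_{k+1}$. For $0<i\le\sigma$ and $0<l\le\tau$, let $Z(i,l)$ be obtained by shortening $\sigma$ to $i$ and $\tau$ to $l$ in every $C_j$. Let $A(i,l)$ be the boundary of its cube. Put $B_i=\bigcup_jT^j_i\in\mathcal{I}_k$, and note that $A(i,\tau)\subseteq B_i$. Let
\[N(i,l)=F\bigl(L(Z(i,l))+{}^{<\omega}\nu\bigr),\]
placed in $\sea$ so that $T\le N(\sigma,\tau)$. By Lemma \ref{room}, $N(i,l)$ is universal over $F(L(Z(i,l)))$.

For $i<\sigma$, the order $[i,\sigma)\times Q$ is contained in the segment $[i,\sigma]\times Q$, which can be replaced by $Q$. So replacement gives a $\K$-embedding of $N(\sigma,\tau)$ into itself that fixes $N(i,\tau)$ and maps $A$ into $A(i+1,\tau)$. With auxiliary colors, it also maps $B_{i'}$ into itself for all $i'\le i$. Thus for tuples $b,b'$ from $N(i,\tau)$ and $D\in\{A\}\cup\{B_{i'}:i'\le i\}$:
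\begin{equation}\label{compress}
b\equiv_{D\cap A(i+1,\tau)}b'\quad\text{implies}\quad b\equiv_Db'.
\end{equation}
In the same way, replacing on both sides, tuples from $N(i,l)$ with the same type over $A(i+1,l+1)$ have the same type over $A$.

For $0<i<\sigma$, choose $c_i$ in $N(i,\tau)$ with $(c_i,A(i,\tau))\equiv(c,g^{-1}A(i,\tau))$. The tuple $c_i$ involves at most $\kappa^{+k}$ letters. So if $\cf i=\kappa^{+(k+1)}$, it lies in $N(i',\tau)$ for some $i'<i$. By Fodor's lemma, there are $i_0$ and an unbounded $S\subseteq(i_0,\sigma)$ such that $c_i$ lies in $N(i_0,\tau)$ for all $i\in S$. By \eqref{compress}, these $c_i$ all have the same type over $A$. Let $c'$ be one of them. Then $(c',A(i,\tau))\equiv(c,g^{-1}A(i,\tau))$ for all $i<\sigma$.

Now fix $i<\sigma$ and choose $b$ in $N(\sigma,\tau)$ with $(b,B_i)\equiv(c,g^{-1}B_i)$. Take $i'\in[i,\sigma)$ such that $b$ and $c'$ lie in $N(i',\tau)$. They have the same type over $B_i\cap A(i'+1,\tau)$, hence over $B_i$ by \eqref{compress}. So $c'$ is a $k$-image.

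Finally, let $c'$ be any $k$-image and $c''$ any $(k+1)$-image. Move both into $N(\sigma,\tau)$ over $T$. They then lie in some $N(i,l)$ with $i<\sigma$ and $l<\tau$. Since $A(i+1,l+1)\in\mathcal{I}_k\cap\mathcal{I}_{k+1}$, they have the same type over this set, hence over $A$. $\dagger_{\text{Claim}}$

\smallskip
Write $T$ as the union of a chain $\langle M_k:k<\omega\rangle$ with $M_k\in\K_{\kappa^{+k}}$. A $(k+1)$-image of $M_{k+1}$ restricts to a $(k+1)$-image of $M_k$. By the Claim, we can move it over $A$ so that it extends any given $k$-image of $M_k$. We thus get an increasing chain of $\K$-embeddings $h_k:M_k\to\sea$ such that $h_k(M_k)$ is a $k$-image of $M_k$. Their union $h$ is elementary. If $a\in A\cap M_k$, then $g(a)$ lies in a member of $\mathcal{I}_k$, so $(h(a),g(a))\equiv(a,a)$. Hence $h$ extends $g$.
\end{proof}

\begin{thm}\label{uq}
$\Un(d,0,\lambda)$ holds for all $d<\omega$ and $\lambda\in\Lambda$.
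\end{thm}
\begin{proof}
By Lemma \ref{up}, it suffices to treat $\lambda=\nu$. The cases $d\le1$ are clear. Assume $\Un(e,0,\nu)$ for all $e\le n$. By Lemma \ref{up},
\begin{equation}\label{triangle}
\Un(e,0,\nu^{+k})\text{ holds whenever }e+k\le n.
\end{equation}
We prove $\Un(n+1,f,\nu)$ by downward induction on $f$. It is trivial for $f=n+1$. Assume $\Un(n+1,f+1,\nu)$, and write $\lambda_d=\nu^{+(n-d)}$. By Lemma \ref{up} and \eqref{triangle}, $\Un(d+1,f+1,\lambda_d)$ holds for $f\le d\le n$.

We claim that $\Wk(d+1,\min(d,f),\lambda_d)$ holds for all $d\le n$. For $d=0$, it says that an automorphism of a model is elementary. To pass from $d-1$ to $d$, use Lemma \ref{diag} if $d\le f$ and Lemma \ref{moved} if $d>f$. Their hypotheses have just been checked. For $d=n$ we get $\Wk(n+1,f,\nu)$, and Lemma \ref{singular} gives $\Un(n+1,f,\nu)$.
\end{proof}

\begin{cor}\label{uq-cor}
In a standard $d$-cube, $\bigcap_{j\in J}T^j\ns\bigcup_{j\notin J}T^j$ for every $J\subseteq d$. (The empty intersection is the top.)
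\end{cor}
\begin{proof}
Let $D=\bigcup_{j\notin J}T^j$. Start from $v=d\setminus J$ and add the members $i$ of $J$ to $v$ one at a time. By Lemma \ref{tuple} for the subcube with top $T[v\cup\{i\}]$, two tuples from $T[v]$ with the same type over $\bigcup_{j\in v}T[v\setminus\{j\}]$ have the same type over $\bigcup_{j\in v}T[v\cup\{i\}\setminus\{j\}]$. At the first step this says that agreement over $D\cap T[v]$ implies agreement over $D\cap T[v\cup\{i\}]$.

To iterate it, we need the same with the directions already added merged into one. We do this directly. Let $J\ne\emptyset$, present the cube by a standard order of type $(\bar\omega,\bar\omega)$, and replace all the colors in $J$ by a single color $i\in J$. The new order differs from a standard order only in that the summand $C_i$ is repeated. As in the proof of Theorem \ref{orders}(2), the two orders generate each other, so the new cube is standard. Its face $i$ is $\bigcap_{j\in J}T^j$, and the union of its other faces is $D$. Apply Lemma \ref{tuple} to this cube.
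\end{proof}

\section{Cubes dominated by a minimal type}\label{fine-sec}

\subsection{Sound sets}

We isolate the consequence of Corollary \ref{uq-cor} that can be passed on to other configurations. Slicing can be iterated: a property holds for \emph{almost all $m$-slices} if, for almost all slices, it holds for almost all of their $(m-1)$-slices. An $m$-slice carries the traces $S^\circ$ of the original sets $S$, and $m$ new submodels $V_1,\dots,V_m$. For $J\subseteq\{1,\dots,m\}$, put $V_J=\bigcap_{j\in J}V_j$ and $V^J=\bigcup_{j\notin J}V_j$. Here $V_\emptyset$ is the whole slice.

\begin{defin}
Let $T\le T'$ be in $\K_\lambda$ and let $D\subseteq T'$. The triple $(T',T,D)$ is \emph{clean} if, whenever $\nu^{+m}\le\lambda$, almost all its $m$-slices satisfy $T^\circ\cap V_J\ns D^\circ\cup V^J$ for all $J$. A set $A$ of cardinality $\lambda$ is \emph{sound} if $(T,T,A)$ is clean for some, equivalently every, $T\in\K_\lambda$ that is limit over $A$.
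\end{defin}

\begin{lem}\label{sound}\
\begin{enumerate}
\item Saturated models in $\K_\lambda$ are sound. If a standard $2$-cube has top $T'$ and faces $T$ and $D$, then $(T',T,D)$ is clean.
\item Let $A$ be sound of cardinality $\lambda^+$, and let $T$ be limit over $A$. For almost all $(\delta,\gamma)$, the triples $(T_\gamma,T_\delta,A_\gamma)$ and $(T_\gamma,T_\gamma,A_\gamma\cup T_\delta)$ are clean.
\item In the situation of (2), $T_\delta\ns A$ for club many $\delta$.
\item Let $(T',T,D)$ be clean and $T\cap D\subseteq A\subseteq T$, with $|A|=\|T\|$. Suppose that $T$ is limit over $A$, that $T'$ is limit over $A\cup D$, and that $A\cup D$ is sound. Then $A$ is sound.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Almost all $m$-slices are standard cubes, so Corollary \ref{uq-cor} applies.

(2) These are the cases of the definition in which the first slice does, or does not, have its index in $J$.

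(3) Let $T'$ be limit over $T$. For almost all $(\delta,\gamma)$, the model $T'_\delta$ is limit over $T_\delta$, the model $T'_\gamma$ is limit over $T_\gamma\cup T'_\delta$, and $T'_\delta\ns A_\gamma$. If $b\equiv_{A_\delta}b'$ are in $T_\delta$, some automorphism of $T'_\delta$ over $A_\delta$ sends $b$ to $b'$. It extends to an automorphism of $T'_\gamma$ over $A_\gamma$. Continue along a club and take the union.

(4) Slices of $T'$ restrict to slices of $T$. Let $b,b'$ in $T^\circ\cap V_J$ have the same type over $V_J\cap(A^\circ\cup(T^\circ\cap V^J))$. Append an enumeration of $A^\circ\cap V_J$ to both, and use that $(T',T,D)$ is clean. This shows that $b$ and $b'$ have the same type over $(A^\circ\cap V_J)\cup D^\circ\cup V^J$. As $A\cup D$ is sound, they have the same type over $A^\circ\cup D^\circ\cup V^J$.
\end{proof}

\subsection{Fine cubes}

For the rest of this section, fix $\lambda_0\in\Lambda$, a saturated $M_*\in\K_{\lambda_0}$, and a minimal $q\in\gS(M_*)$.

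\begin{lem}\label{unique-q}
If $M\ge M_*$ is saturated of cardinality $\lambda$, then all realizations of $q$ outside $M$ have the same type over $M$.
\end{lem}
\begin{proof}
By induction on $\lambda$, using Lemma \ref{sound}(1),(3).
\end{proof}

\begin{defin}
Let $u$ be finite and $\lambda>\lambda_0$. A \emph{marked cube} of cardinality $\lambda$ consists of an increasing family $\langle M_v:v\subseteq u\rangle$ of saturated extensions of $M_*$ in $\K_\lambda$, and realizations $a_i\in M_{\{i\}}\setminus M_{u\setminus\{i\}}$ of $q$, for $i\in u$. A \emph{marked boundary} is the same without the top $M_u$. (If $u=\{i\}$, we only ask that $a_i\notin M_\emptyset$.) We identify a marked boundary with the union of its models and marks, and write $\partial X$ for the boundary of $X$.

A \emph{morphism} is a family of $\K$-embeddings $M_v\to M'_v$ that commutes with the inclusions, fixes $M_*$ and preserves the marks. We write $X\le X'$ if the inclusions form a morphism. For $w\subseteq v\subseteq u$, the \emph{interval} $[w,v]$ is the marked cube $\langle M_{w\cup t}:t\subseteq v\setminus w\rangle$.

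We define \emph{fine} by induction on $|u|$. A marked boundary is fine if all its intervals $[w,v]$, $v\ne u$, are fine. A marked cube $X$ is fine if all its proper intervals are fine and, when $u\neq\emptyset$,
\begin{itemize}
\item[$(\ast)$] for every fine boundary $A'\ge\partial X$ of cardinality $\lambda$, the type of $M_u$ over $\partial X$ has only one extension to a type over $A'$.
\end{itemize}
\end{defin}

Let $A$ be a fine boundary with $|u|\ge2$, and let $i\in u$. Then
\begin{equation}\label{split}
A=M_{u\setminus\{i\}}\cup A^i ,
\end{equation}
where $A^i=\langle M_{t\cup\{i\}}:t\subsetneq u\setminus\{i\}\rangle$. The model $M_{u\setminus\{i\}}$ is the top of the fine cube $Y=[\emptyset,u\setminus\{i\}]$, and $A^i$ is a fine boundary with $\partial Y\le A^i$.

\begin{lem}\label{elem}
Every morphism from a fine boundary to a marked boundary is induced by an automorphism of $\sea$.
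\end{lem}
\begin{proof}
For $|u|=1$, use Lemma \ref{unique-q}. Otherwise use \eqref{split}. By induction, we may assume that the morphism is the identity on $A^i$. Then apply $(\ast)$ for $Y$.
\end{proof}

\begin{lem}\label{one-mark}
Let $|u|\ge2$, and suppose that $\langle M_v:v\subsetneq u\rangle$ and $\langle a_i:i\in u\rangle$ are such that $[\emptyset,v]$ is a fine cube for every $v\ne u$. If $a_i\notin M_{u\setminus\{i\}}$ for one $i\in u$, then this holds for all $i\in u$, and so the family is a fine boundary.
\end{lem}
\begin{proof}
We first show: if $(M,N,a)$ is a fine $1$-cube, and $M'\ge M$ is saturated of the same cardinality with $a\notin M'$, then $N\cap M'=M$. Suppose $b\in(N\cap M')\setminus M$. Choose $b'\ne b$ with $b'\equiv_Mb$, and $M''$ limit over $M'\cup\{b'\}$. By Lemmas \ref{big} and \ref{unique-q}, we can move $b'$ and $M''$ over $M'$ so that $a\notin M''$. Some automorphism of $M''$ over $M$ sends $b$ to $b'$. By Lemma \ref{unique-q}, $b\equiv_{M\cup\{a\}}b'$. By $(\ast)$, $b\equiv_{M'}b'$, which is absurd.

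Now let $j\ne i$. Apply this to $M=M_{u\setminus\{i,j\}}$, $N=M_{u\setminus\{j\}}$, $a=a_i$ and $M'=M_{u\setminus\{i\}}$. Since $a_j\in M'\setminus M$, we get $a_j\notin N$.
\end{proof}

\begin{lem}\label{embed}
Let $X\le X'$ be both fine cubes, or both fine boundaries, of cardinality $\lambda$.
\begin{enumerate}
\item If $W$ is marked, of the same shape and of cardinality $\lambda^+$, then there is a morphism $X\to W$, and every such morphism extends to $X'$.
\item Suppose that $X=W^0\le W^1\le\dots\le W^{|u|}$ are marked boundaries of cardinality $\lambda$, and that each model of $W^{l+1}$ is limit over the corresponding model of $W^l$. Then there is a morphism $X'\to W^{|u|}$ over $X$.
\item Let $W,W'$ be marked, of the same shape and of cardinality $\lambda^+$, with $W_\delta$ and $W'_\delta$ fine for club many $\delta$. Then $W\cong W'$. Moreover, every isomorphism between fine subobjects of cardinality $\lambda$ extends to an isomorphism $W\cong W'$.
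\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lemma \ref{elem}, we may assume that the given morphism is an inclusion. Define the extension $f$ on $M'_v$ by induction on $|v|$. For $v\ne\emptyset$, the map already defined on the boundary of $[\emptyset,v]$ in $X'$ is elementary, by Lemma \ref{elem}. By $(\ast)$ for $[\emptyset,v]$ in $X$, its union with $\id_{M_v}$ is elementary. By saturation, this extends to an embedding of $M'_v$ into the corresponding model of $W$. The case $v=\emptyset$, and the existence of a morphism, are simpler.

(2) Use the same construction, sending $M'_v$ into $W^{|v|+1}$.

(3) Go back and forth using (1), keeping the domains at limit stages in the club.
\end{proof}

\begin{thm}\label{fine}
Let $\lambda\ge\lambda_0^{++}$ and let $u$ be finite and nonempty.
\begin{enumerate}
\item Fine boundaries on $u$ of cardinality $\lambda$ exist, and they are sound.
\item If $X$ is a fine cube on $u$ of cardinality $\lambda$, then $X_\delta$ is fine for club many $\delta<\lambda$.
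\item Every fine boundary on $u$ of cardinality $\lambda$ is the boundary of a fine cube.
\end{enumerate}
\end{thm}
\begin{proof}
We use induction on $d=|u|$, for all $\lambda$ at once. The analog of (2) for $d=0$ holds by Fact \ref{struct}(2). By (2) in lower dimensions, Lemma \ref{embed}(3) applies to fine boundaries of dimension at most $d$ and to fine cubes of dimension less than $d$. In particular, these are unique up to isomorphism in each cardinality $\lambda\ge\lambda_0^{++}$.

\smallskip
(1) For existence, fix $i\in u$. Take a fine cube on $u\setminus\{i\}$ and a realization $a_i$ of $q$ outside its top. Add the models $M_{t\cup\{i\}}$, $t\subsetneq u\setminus\{i\}$, by induction on $|t|$, using Lemma \ref{one-mark} and (3) in lower dimensions.

For $d=1$, the boundary is $M\cup\{a\}$. It is sound because $M$ is sound, and because in almost all slices $a$ lies in every $V_j$ and can be appended to the tuples.

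Let $d\ge2$, and decompose $A$ as in \eqref{split}. Let $W$ be a fine cube on $u\setminus\{i\}$ of cardinality $\lambda^+$, with top $N$ and boundary $D$. Let $T$ be limit over $N$. By induction, $D$ is sound. Below, all ordinals are taken from a sufficiently thin club and have cofinality $\omega$. We may assume that $Y=W_\delta$. By Lemma \ref{embed}(1), Lemma \ref{elem} and $(\ast)$ for $Y$, we may also assume that $A^i\le D$. So $A=N_\delta\cup A^i$.

We first show that $N_\delta\cup D_\gamma$ is sound for $\gamma>\delta$. The slice $(T_\gamma,N_\gamma,T_\delta)$ is a standard $2$-cube, so $T_\gamma$ is limit over $D_\gamma\cup T_\delta$. By Lemma \ref{sound}(2), this set is sound. For $\gamma'>\gamma$, the triple $(T_{\gamma'},N_{\gamma'},T_\delta)$ is clean by Lemma \ref{sound}(1), and $N_{\gamma'}$ is limit over $N_\gamma$. Now Lemma \ref{sound}(4) shows that $N_\delta\cup D_\gamma$ is sound.

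By Lemma \ref{embed}(3), some automorphism of $D$ sends $D_\delta$ onto $A^i$. By Lemma \ref{elem}, it extends to an automorphism $\pi$ of $T$. Choose $\gamma>\delta$ with $\pi[T_\gamma]=T_\gamma$, and put $T^\flat=\pi[T_\delta]$. By Lemma \ref{sound}(2), the triple $(T_\gamma,T^\flat,D_\gamma)$ is clean. Moreover $T^\flat\cap D_\gamma=A^i$, the model $T^\flat$ is limit over $A^i$, and $T_\gamma$ is limit over $T^\flat\cup D_\gamma$.

A limit model over $A$ is isomorphic to $T^\flat$ over $A^i$. So there is $N'\equiv_{A^i}N_\delta$ such that $T^\flat$ is limit over $N'\cup A^i$. By $(\ast)$ for $Y$, we have $N'\equiv_{D_\gamma}N_\delta$, and so $N'\cup D_\gamma$ is sound. By Lemma \ref{sound}(4), $N'\cup A^i$ is sound. Hence so is its conjugate $A$.

\smallskip
(2) Only $(\ast)$ for $X_\delta$ has to be checked. Let $M$ be the top of $X$. By filtering a fine boundary of cardinality $\lambda^+$, and by uniqueness, we find fine boundaries $\partial X=W^0\le\dots\le W^d$ of cardinality $\lambda$ in which each model is limit over its predecessor. Let $T$ be limit over a saturated model containing $M\cup W^d$. For club many $\delta<\lambda$:
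\begin{itemize}
\item the sequence $\langle W^l_\delta:l\le d\rangle$ is as in Lemma \ref{embed}(2), and $T_\delta$ is limit over $M_\delta\cup W^d_\delta$, by Lemma \ref{slices}(2) for $1$-cubes;
\item $T_\delta\ns\partial X$, by (1) and Lemma \ref{sound}(3).
\end{itemize}
Let $M'\equiv_{\partial X_\delta}M_\delta$. Move $M'$ into $T_\delta$ over $W^d_\delta$. Then $M'\equiv_{\partial X}M_\delta$. By $(\ast)$ for $X$, we get $M'\equiv_{W^d}M_\delta$. So the type of $M_\delta$ over $\partial X_\delta$ has only one extension to $W^d_\delta$. By Lemmas \ref{embed}(2) and \ref{elem}, this gives $(\ast)$ for $X_\delta$.

\smallskip
(3) Let $A$ be a fine boundary on $u$ of cardinality $\lambda^+$, and let $T$ be limit over $A$. Let $E$ be a club of $\delta$ such that $A_\delta$ is fine and $T_\delta\ns A$. It suffices to complete one $A_\delta$, $\delta\in E$.

\smallskip\noindent\underline{Claim}: For some $\delta\in E$ there is a saturated $N\supseteq A_\delta$ in $\K_\lambda$ whose type over $A_\delta$ has only one extension to each $A_\gamma$, $\gamma>\delta$.

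\noindent\underline{Proof of Claim}: Suppose not. For $\xi<\lambda^+$ we build increasing continuous sequences of ordinals $\delta_\xi\in E$, saturated models $N_\xi\in\K_\lambda$, and elementary maps $e_\xi:A_{\delta_\xi}\to N_\xi$ over $M_*$, such that
\[\text{no $b$ in $T_{\delta_\xi}$ satisfies }(b,A_{\delta_{\xi+1}})\equiv(N_\xi,e_{\xi+1}A_{\delta_{\xi+1}}).\]
At limit stages, $N_\xi$ is saturated by Fact \ref{struct}(2), and $e_\xi$ is elementary by Lemma \ref{elem}. Given stage $\xi$, pull the type of $N_\xi$ back along $e_\xi$ to a type $r$ over $A_{\delta_\xi}$. By assumption, $r$ has two extensions to some $A_{\delta_{\xi+1}}$. Since $T_{\delta_\xi}\ns A$, at most one of them is realized in $T_{\delta_\xi}$. Let $N'$ realize one that is not. Take an automorphism extending $e_\xi$ that sends $N'$ to $N_\xi$, and let $e_{\xi+1}$ be its restriction to $A_{\delta_{\xi+1}}$. Let $N_{\xi+1}$ contain $N_\xi$ and the range of $e_{\xi+1}$.

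By Lemma \ref{elem}, $e=\bigcup_\xi e_\xi$ is elementary. So there is a $\K$-embedding $h:\bigcup_\xi N_\xi\to T$ with $he=\id_A$. For club many $\xi$ we have $h[N_\xi]\subseteq T_{\delta_\xi}$, a contradiction. $\dagger_{\text{Claim}}$

\smallskip
Add $N$ to $A_\delta$ as its top. For $w\subsetneq u$, let $A^w$ be the boundary of the interval $[w,u]$ of $A$. We show by induction on $|w|$ that the type of $N$ over $A^w_\delta$ has only one extension to each $A^w_\gamma$, $\gamma\in E$. By Lemmas \ref{embed}(1) and \ref{elem}, this gives $(\ast)$ for all the intervals $[w,u]$.

The case $w=\emptyset$ is the Claim. Let $w'=w\cup\{i\}\ne u$, and let $N'\equiv_{A^{w'}_\delta}N$. Let $M$ be the model of $A_\delta$ indexed by $u\setminus\{i\}$. By $(\ast)$ for $[w,u\setminus\{i\}]$, we can move $N'$ over $A^{w'}_\gamma$ so that its copy of $M$ becomes $M$ itself. By \eqref{split}, $N'\equiv_{A^w_\delta}N$. By induction, $N'\equiv_{A^w_\gamma}N$, which suffices.
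\end{proof}

\subsection{Fine systems}

Let $\lambda=\lambda_0^{++}$. A \emph{fine system} on a set $J$ consists of models $M_v\in\K_\lambda$, for finite $v\subseteq J$, and marks $a_i$, for $i\in J$, such that every $[\emptyset,v]$ is a fine cube. For $J'\subseteq J$, let $M(J')$ be the directed union of the $M_v$ with $v\subseteq J'$. It is $\lambda$-saturated, it has cardinality $\lambda+|J'|$, and it omits $a_i$ for $i\notin J'$.

\begin{cor}\label{system}
Let $N$ and $N'$ be $\lambda^+$-saturated. Consider a fine system on $J$ with $M(J)\le N$. Let $i\notin J$, and let $a\in N\setminus M(J)$ realize $q$.
\begin{enumerate}
\item The system extends inside $N$ to a fine system on $J\cup\{i\}$ with $a_i=a$.
\item If $f:M(J)\to N'$ is a $\K$-embedding over $M_*$, and $a'\in N'\setminus f[M(J)]$ realizes $q$, then $f$ extends to a $\K$-embedding $M(J\cup\{i\})\to N'$ sending $a$ to $a'$.
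\end{enumerate}
\end{cor}
\begin{proof}
Treat $M_{v\cup\{i\}}$ by induction on $|v|$. For (1), its boundary is fine by Lemma \ref{one-mark}. Theorem \ref{fine}(3) gives a top, which can be moved into $N$ over the boundary. For (2), the image of its boundary is a marked boundary by Lemma \ref{one-mark}. So the map on the boundary is elementary by Lemma \ref{elem}, and it extends into $N'$ by saturation.
\end{proof}

\section{The categoricity transfer}\label{transfer-sec}

\subsection{Vaughtian pairs}

In this subsection we assume only Hypothesis \ref{hyp}. Call $\lambda$ \emph{suitable} if $\kappa<\lambda<\mu$, or if $\lambda=\kappa$ and $\K$ is categorical in $\kappa$. In the second case we call every model in $\K_{\ge\kappa}$ $\kappa$-saturated. For suitable $\lambda$, the $\lambda$-saturated models form an AEC whose members of cardinality $\lambda$ are the limit models.

A \emph{Vaughtian pair in $\lambda$} is a triple $(M,N,p)$, where $M\le N$ are distinct limit models in $\K_\lambda$ and $p\in\gS(M)$ is minimal and omitted in $N$. The next lemma is essentially in \cite{sh394} and \cite{gv}.

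\begin{lem}\label{vp}
Let $\lambda$ be suitable. If there is a Vaughtian pair in $\lambda$, then some model in $\K_{\lambda^+}$ is not saturated. If there is none, then every $\lambda$-saturated model of cardinality greater than $\lambda$ is $\lambda^+$-saturated.
\end{lem}
\begin{proof}
Let $(M,N,p)$ be a Vaughtian pair. By Lemma \ref{types}(1), every limit $M'\ge M$ in $\K_\lambda$ has a proper limit extension with no new realization of $p$. A continuous chain of length $\lambda^+$ of such extensions omits $p$.

Now assume that there is no Vaughtian pair. Let $N$ be $\lambda$-saturated with $\|N\|>\lambda$. Let $M\le N$ and $M'\ge M$ be limit models in $\K_\lambda$, and fix a minimal $p\in\gS(M)$. We build continuous chains of limit models $M_i\le N$ and $M'_i$ in $\K_\lambda$, and increasing embeddings $f_i:M_i\to M'_i$, starting from the inclusion of $M$ in $M'$. Suppose that $c\in M'_i\setminus f_i[M_i]$ realizes $p$. Some $b\in N\setminus M_i$ realizes $p$. By minimality, we can choose $f_{i+1}$ sending $b$ to $c$. With bookkeeping, after $\lambda\cdot\omega$ steps the range contains all realizations of $p$ in the target. As there is no Vaughtian pair, the map is onto. Its inverse embeds $M'$ into $N$ over $M$.
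\end{proof}

\begin{lem}\label{orth}
Let $(M,N,p)$ be a Vaughtian pair in $\lambda$, and let $r\in\gS(M)$ be realized in $N\setminus M$. Let $M'\ge M$ be limit in $\K_\lambda$. Let $b$ realize the nonforking extension of $r$ to $M'$, and let $c\notin M'$ realize $p$. Then some limit model in $\K_\lambda$ contains $M'\cup\{b\}$ and omits $c$. The type of $bc$ over $M'$ does not depend on the choice of $b$ and $c$.
\end{lem}
\begin{proof}
By Lemma \ref{types}(1), there is a limit $N'\supseteq M'\cup\{b\}$ with no realization of $p$ outside $M'$. So $c$ realizes the unique nonalgebraic extension of $p$ to $N'$.
\end{proof}

\begin{lem}\label{vp-up}
Let $\lambda$ be suitable, let $(M,N,p)$ be a Vaughtian pair in $\lambda$, and let $b\in N\setminus M$.
\begin{enumerate}
\item If $\lambda^+<\mu$, there are saturated $M^+\le N^+$ in $\K_{\lambda^+}$, with $M\le M^+$, $N\le N^+$ and $b\notin M^+$, such that $N^+\setminus M^+$ contains no realization of $p$. They form a Vaughtian pair with some extension of $p$.
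\item If $\lambda^{+\omega}<\mu$, there is a Vaughtian pair in $\lambda^{+\omega}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Build continuous chains $M_i\le N_i$, $i<\lambda^+$, starting from $M\le N$. Each model is limit over its predecessor, and $\tp(b/M_i)$ does not fork over $M$. The last condition is preserved at limits by Fact \ref{struct}(3). Given $c\in N_i\setminus M_i$ realizing $p$, take $M'$ limit over $M_i\cup\{c\}$, and let $b'$ realize the nonforking extension of $\tp(b/M)$ to $M'$. By Lemma \ref{orth}, $b'c\equiv_{M_i}bc$. So a conjugate of $M'$ that contains $c$ can serve as $M_{i+1}$. With bookkeeping, the unions $M^+$ and $N^+$ are as required. By Lemmas \ref{big} and \ref{types}(2), $p$ has a minimal extension over some saturated model in $\K_{\lambda^+}$. That model is isomorphic to $M^+$ over $M$.

(2) Choose an increasing chain of minimal types $p_k$ over limit models in $\K_{\lambda^{+k}}$, with $p_0=p$. Extend an upper bound of this chain to a minimal type $p^*$ over a saturated $M^*\in\K_{\lambda^{+\omega}}$. Write $M^*$ as an increasing union of limit models $M^*_k\in\K_{\lambda^{+k}}$, where $M^*_k$ contains the domain of $p_k$. Each $p^*\rest M^*_k$ is minimal, and $(M^*_0,p^*\rest M^*_0)\cong(M,p)$ by Lemma \ref{types}(1).

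Using (1) repeatedly, build increasing pairs $M_k\le N_k$ with $b\notin M_k$, and increasing isomorphisms $f_k:M^*_k\cong M_k$, such that $N_k$ omits $f_k(p^*\rest M^*_k)$. The unions form a Vaughtian pair with the image of $p^*$.
\end{proof}

\subsection{The transfer for saturated models}

We now assume again that $\mu\ge\kappa^{+(\omega+\omega)}$, and use the notation of Hypothesis \ref{hyp2}.

\begin{thm}\label{no-vp}
There is no Vaughtian pair in any suitable cardinal below $\kappa^{+(\omega+\omega)}$.
\end{thm}
\begin{proof}
Suppose there is one. By Lemma \ref{vp-up}(2), there is one in some $\lambda_0\in\Lambda$. Let $q\in\gS(M_*)$ be its minimal type, and put $\lambda=\lambda_0^{++}$. By Lemma \ref{vp-up}(1), there is a Vaughtian pair $(M,N,p)$ in $\lambda$ with $p$ extending $q$. By Lemma \ref{unique-q}, every realization of $q$ outside $M$ realizes $p$. Let $r\in\gS(M)$ be realized in $N\setminus M$. By Lemma \ref{big} and Corollary \ref{system}(1), there is a fine system on $\mu$ with $M_\emptyset=M$.

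We show by induction on $|v|$ that $r$ has only one extension to $M_v$. Assume this for $v$, let $i\notin v$, and let $b,b'$ realize $r$. Both realize the nonforking extension of $r$ to $M_v$. By Lemma \ref{orth}, some automorphism $\pi$ over $M_v\cup\{a_i\}$ sends $b'$ to $b$, and some saturated $M'\supseteq M_v\cup\{b\}$ in $\K_\lambda$ omits $a_i$. By $(\ast)$ for $[v,v\cup\{i\}]$, we have $\pi M_{v\cup\{i\}}\equiv_{M'}M_{v\cup\{i\}}$. Hence $b\equiv_{M_{v\cup\{i\}}}b'$.

The unique extension is the nonforking one, so it is nonalgebraic. Thus $M(\mu)$ omits $r$. But $M(\mu)$ has cardinality $\mu$, so it is saturated, a contradiction.
\end{proof}

\begin{thm}\label{transfer}
For every $\rho>\kappa$, any two $\kappa^+$-saturated models of cardinality $\rho$ are isomorphic. Types over a $\kappa^+$-saturated model are determined by their restrictions to submodels of cardinality at most $\nu^{++}$.
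\end{thm}
\begin{proof}
Take $\lambda_0=\nu$ and $\lambda=\nu^{++}$. By Theorem \ref{no-vp} and Lemma \ref{vp}, a $\kappa^+$-saturated model of cardinality $\rho$ is $\min(\rho,\lambda^+)$-saturated. So we may assume that $\rho>\lambda$, and that the given models $N$ and $N'$ are $\lambda^+$-saturated and contain $M_*$.

Suppose that $M_*\le N^-\le N$, where $N^-\ne N$ is $\lambda$-saturated. Then $q$ is realized in $N\setminus N^-$. Indeed, an $\omega$-chain gives a saturated $N_0\le N$ in $\K_\lambda$ such that $M_*\le N_0\not\subseteq N^-$ and $N_0\cap N^-$ is a saturated model in $\K_\lambda$. By Lemma \ref{unique-q}, the nonalgebraic extension of $q$ to $N_0\cap N^-$ is minimal. By Theorem \ref{no-vp}, it is realized in $N_0$.

List the realizations of $q$ in $N$ and in $N'$ in order type $\rho$, with repetitions if needed. Using Corollary \ref{system}, build a fine system on $\rho$ inside $N$, together with an embedding $f:M(\rho)\to N'$ over $M_*$. At stage $\alpha$, let $a_\alpha$ be the first realization outside $M(\alpha)$, and send it to the first realization outside $f[M(\alpha)]$. These exist by the previous paragraph, since $\|M(\alpha)\|<\rho$. In the end all realizations on both sides are covered. By the previous paragraph again, $M(\rho)=N$ and $f$ is onto.

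For the second statement, let $b$ and $b'$ have the same type over every submodel of $N=M(\rho)$ of cardinality $\lambda$. Continue the system inside a $\lambda^+$-saturated extension of $N$, so as to get a fine system on $\rho\cup J$ whose union contains $b$ and $b'$. Here $J$ is disjoint from $\rho$, and we may take $|J|>\lambda$. Choose finite $v\subseteq\rho$ and $w\subseteq J$ with $b,b'\in M_{v\cup w}$. For finite $t\subseteq\rho$, the model $N_t=M(v\cup t\cup J)$ is $\lambda^+$-saturated by Lemma \ref{vp}. So there is a $\K$-embedding $g:M_{v\cup w}\to N_\emptyset$ over $M_v$ with $g(b)=b'$.

We define coherent embeddings $f:M_s\to N_{s\cap\rho}$, for finite $s\subseteq\rho\cup w$, by induction on $|s|$. If $s\subseteq\rho$, use the identity. If $s\subseteq v\cup w$, use $g$. Otherwise, $|s|\ge2$ and $s$ contains some $i\in\rho\setminus v$. Then $f(a_i)=a_i$ lies outside $N_{(s\cap\rho)\setminus\{i\}}$, hence outside $f[M_{s\setminus\{i\}}]$. By Lemmas \ref{one-mark} and \ref{elem}, the map on the boundary of $[\emptyset,s]$ is elementary. So it extends to $M_s$ by saturation. The union of these maps is a $\K$-embedding that fixes $N$ and sends $b$ to $b'$.
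\end{proof}

\section{The categoricity spectrum}

We drop Hypothesis \ref{hyp}. Let $\K$ be an AEC with amalgamation and arbitrarily large models, and let $\kappa=\LS(\K)$. We discard the models of cardinality less than $\kappa$. The following are theorems of ZFC. Part (2) is Shelah's version of Morley's omitting type theorem.

\begin{fact}[{\cite[Facts 9.3, 9.4 and the proof of Lemma 9.6]{vasey}}]\label{spec-fact}\
\begin{enumerate}
\item $\Cat(\K)$ is closed under suprema of increasing sequences.
\item If $\mu>\kappa$ and every model in $\K_\mu$ is $\kappa^+$-saturated, then for some $\chi<h(\kappa)$ every model in $\K_{\ge\chi}$ is $\kappa^+$-saturated.
\item Suppose $\Cat(\K)\ne\emptyset$. Having a common extension, up to isomorphism, is an equivalence relation on $\K$. Exactly one class $\K^*$ has arbitrarily large models. It is an AEC with amalgamation and joint embedding, and $\LS(\K^*)=\kappa$. We have $\K_{\ge\chi}=\K^*_{\ge\chi}$ for every $\chi\in\Cat(\K)$, and also for some $\chi<h(\kappa)$.
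\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{main}]
The class $\K^*$ satisfies Hypotheses \ref{hyp} and \ref{hyp2}. Its model of cardinality $\mu$ is saturated. By Fact \ref{spec-fact}(2),(3) and Theorem \ref{transfer}, $\K$ is categorical in some cardinal below $h(\kappa)$. So $\chi:=\min\Cat(\K)<h(\kappa)$, and $\K_{\ge\chi}=\K^*_{\ge\chi}$.

Every model of cardinality greater than $\chi$ is $\kappa^+$-saturated. If $\chi>\kappa$, this is because the unique model in $\K_\chi$ is $\kappa^+$-saturated, by Fact \ref{struct}(2). If $\chi=\kappa$, it follows from Theorem \ref{no-vp} and Lemma \ref{vp}. By Theorem \ref{transfer}, $\Cat(\K)=[\chi,\infty)$, and $\K$ is $(\chi+\kappa^{+(\omega+2)})$-tame.
\end{proof}

\begin{cor}\label{conj-cor}
Let $\K$ be any AEC with amalgamation that is categorical in some $\mu\ge h(\LS(\K))$. Then there is $\chi<h(\LS(\K))$ such that $\K$ is $\chi$-tame and categorical in every cardinal $\mu'\ge\chi$.
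\end{cor}
\begin{proof}
An AEC with a model of cardinality $h(\LS(\K))$ has arbitrarily large models \cite[I.1.11]{shbook}. Also $\LS(\K)^{+(\omega+\omega)}<h(\LS(\K))$. So Theorem \ref{main} applies.
\end{proof}

\begin{cor}\label{list}
Let $\K$ be an AEC with amalgamation and arbitrarily large models, and let $\kappa=\LS(\K)$. Then $\Cat(\K)$ is exactly one of the following:
\begin{enumerate}
\item the empty set;
\item $[\kappa^{+\alpha},\kappa^{+\beta}]$, for some $\alpha\le\beta<\omega+\omega$;
\item $[\kappa^{+m},\kappa^{+n}]\cup\{\kappa^{+\omega}\}$, for some $m\le n<\omega$;
\item $[\chi,\infty)$, for some $\chi<h(\kappa)$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{main}, we may assume that $\Cat(\K)$ is a nonempty subset of $[\kappa,\kappa^{+(\omega+\omega)})$. By Fact \ref{spec-fact}(1), it has a maximum.

Suppose that $\mu_1<\lambda^+$ are both in $\Cat(\K)$. Then $\K_{\ge\mu_1}$ satisfies Hypothesis \ref{hyp} with $\mu=\lambda^+$, and every cardinal in $[\mu_1,\lambda]$ is suitable. The model in $\K_{\lambda^+}$ is saturated, so by Lemma \ref{vp} there is no Vaughtian pair in $\lambda$. By Lemma \ref{vp-up}, there is none in $[\mu_1,\lambda]$. By Lemma \ref{vp} again, all models with cardinality in $(\mu_1,\lambda^+]$ are saturated. Hence $[\mu_1,\lambda^+]\subseteq\Cat(\K)$. The only limit cardinal in $(\kappa,\kappa^{+(\omega+\omega)})$ is $\kappa^{+\omega}$, so (2) or (3) holds.
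\end{proof}

Cases (1) and (4) occur, and so does case (2) with $\beta$ finite \cite[Example 9.10]{vasey}. By Fact \ref{vasey-fact}, the remaining possibilities can only occur if WGCH fails.

\begin{question}
Is it consistent that an AEC $\K$ with amalgamation and arbitrarily large models has a bounded categoricity spectrum that reaches $\LS(\K)^{+\omega}$?
\end{question}

\end{document}
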